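\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
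\numberwithin{equation}{section}

\title{Critical well-posedness for the periodic dNLS hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q55. Secondary: 37K10}
\keywords{dNLS hierarchy --- periodic data --- global well-posedness --- renormalisation}

\begin{document}

\begin{abstract}
We determine the Sobolev spaces in which the higher-order equations of the dNLS (Kaup--Newell) hierarchy are well-posed on the torus. For $j\ge2$ the $j$th equation is globally well-posed in $H^s(\T)$, for data of any size, if $s\ge j-1$, and its solution map is discontinuous if $s<j-1$. We then remove this obstruction. Once lower equations of the hierarchy are added as counterterms, with conserved coefficients, every equation of the hierarchy is globally well-posed in $H^s(\T)$ for all $s\ge0$. This includes the scaling critical space $L^2(\T)$.

The proofs rest on a Liouville theorem for harmonic functions on the spectral curve of an $L^2$ potential, and on an estimate for transfer matrices in time that is uniform over all flows of the hierarchy.
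\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The derivative nonlinear Schr\"odinger (dNLS) equation
\begin{equation}\label{dnls}
\begin{cases} i\partial_tu+\partial_x^2u+i\partial_x(|u|^2u)=0\\ u(t=0)=u_0\end{cases}
\end{equation}
models Alfv\'en waves in a plasma and is completely integrable~\cite{KN}. Its conserved quantities generate a sequence of equations
\begin{equation}\label{jth}
i\partial_tu+(-1)^{j+1}\partial_x^{2j}u=\partial_xF_j(u),\qquad j\in\N,
\end{equation}
called the dNLS hierarchy. Here $F_j$ is a polynomial in $u$, $\bar u$ and their derivatives, whose cubic terms carry $2j-2$ derivatives. For every $j$ the scaling critical Sobolev space is $L^2$.

Adams~\cite{Adams} developed a well-posedness theory for~\eqref{jth} on the line, where smoothing estimates recover the derivatives in the nonlinearity. No such estimates hold on the torus. His periodic results are all negative, and he raised the question whether renormalisation or integrability can yield any positive one. Large data pose a second difficulty, because the conserved energies are coercive only for small mass.

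In this paper we answer that question for all $j\ge 2$ and without any restriction on the mass. Equation~\eqref{jth} is globally well-posed in $H^s(\T)$ exactly when $s\ge j-1$. Below this threshold, high frequencies of negligible norm move the rest of the solution along lower flows of the hierarchy. We show that this is the only obstruction. After that motion has been subtracted, the equation is globally well-posed in $L^2(\T)$, however large its order.

We never estimate the difference of two solutions. Instead we attach to each flow a harmonic function on the spectral curve of the datum, and prove that the solution is a continuous function of the datum and of this harmonic function.

\subsection{Notation}
Let $\T=\R/\Z$; other periods follow by scaling. Integrals without limits are over $\T$. We write $q=\sum_{\xi\in\pi\Z}\hat q(\xi)e^{-2i\xi x}$, so that $D=\frac i2\partial_x$ has symbol $\xi$. The disc $\{|k|<r\}$ is denoted by $\D_r$, its upper half by $\D_r^+$, and $S_\delta=\{\delta\le\arg k\le\pi-\delta\}$. Matrices carry the operator norm, and $\sigma_2,\sigma_3$ are the usual Pauli matrices.

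\subsection{Organisation of the paper}
Section~\ref{s:hier} introduces the hierarchy and its spectral problem. Section~\ref{s:res} reviews earlier work and contains our theorems. Standard inequalities are collected in Section~\ref{s:known}, and the new estimates are proved in Section~\ref{s:est}. The theorems are deduced in Section~\ref{s:proofs}.

\section{Description of the periodic dNLS hierarchy}\label{s:hier}

The algebra in this section is classical, see~\cite{KN,Sasaki}.

\subsection{The spectral problem}
For $q\in L^2(\T)$ consider
\begin{equation}\label{lax}
\psi_x=U\psi,\qquad U=\begin{pmatrix}-ik&\lambda q\\-\lambda\bar q&ik\end{pmatrix},\qquad k=\lambda^2 .
\end{equation}
Let $\Psi(x)$ be the fundamental matrix with $\Psi(0)=I$, and $M(x)=\Psi(x+1)\Psi(x)^{-1}$. Both are entire in $\lambda$ and continuous in $q$, locally uniformly in $\lambda$. They inherit the symmetries
\begin{equation}\label{sym}
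U(-\lambda)=\sigma_3U(\lambda)\sigma_3,\qquad \overline{U(\bar\lambda)}=\sigma_2U(\lambda)\sigma_2 .
\end{equation}
A matrix function of determinant one obeying~\eqref{sym} is unitary for real $\lambda$. Its norm is a function of $k$ that is invariant under $k\mapsto\bar k$.

The discriminant $\Delta=\tr M$ is a real entire function of $k$, which is non-constant by Lemma~\ref{l:compact} below. Put
\[
\Sigma=\Delta^{-1}([-2,2]),\qquad E=\{\xi\in\R:|\Delta(\xi)|<2\}.
\]
The spectrum $\Sigma$ contains $[0,\infty)$, has zero area and meets every circle in a finite set. In general it is not real. Off $\Sigma$ we denote by $\mu$ the eigenvalue of $M$ with $|\mu|>1$. The function $\gamma=\log|\mu|$, extended by zero to $\Sigma$, is continuous and subharmonic, and it is harmonic off $\Sigma$.

Let $\psi$ and $\varphi$ be Floquet solutions with multipliers $\mu$ and $\mu^{-1}$. If $\psi_1$ and $\varphi_2$ do not vanish, then $Y=\lambda\psi_2/\psi_1$ and $Z=\lambda\varphi_1/\varphi_2$ are periodic and
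\begin{equation}\label{ric}
Y'=2ikY-k\bar q-qY^2,\qquad Z'=-2ikZ+kq+\bar qZ^2 .
\end{equation}
With $\cR=(1-\partial_x/2ik)^{-1}$ we obtain
\begin{equation}\label{fix}
Y=\tfrac1{2i}\cR\bigl(\bar q+k^{-1}qY^2\bigr),\qquad \mu=e^\Lambda,\quad \Lambda:=-ik+\int qY\,dx .
\end{equation}
The periodic matrix
\[
\cL=\frac{2M-\Delta}{\mu-\mu^{-1}}=\begin{pmatrix}\sA&\lambda^{-1}\sB\\\lambda^{-1}\sC&-\sA\end{pmatrix},\qquad
(\sA,\sB,\sC)=\frac{(k+YZ,\,-2kZ,\,2kY)}{k-YZ},
\]
solves $\cL_x=[U,\cL]$, that is
\begin{equation}\label{abc}
\sA'=q\sC+\bar q\sB,\qquad \sB'=-2ik\sB-2kq\sA,\qquad \sC'=2ik\sC-2k\bar q\sA .
\end{equation}
Since $\frac12(I+\cL)$ is the eigenprojection of $M$ for $\mu$, along any curve of potentials
\begin{equation}\label{var}
\frac{d}{dt}\log\mu=\frac12\int(\sC q_t-\sB\bar q_t)\,dx .
\end{equation}

\subsection{The hierarchy equations}
The formal solutions $\sum k^{-n}Y_n$ and $\sum k^{-n}Z_n$ of~\eqref{ric} are given by
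\begin{equation}\label{rec}
Y_0=\frac{\bar q}{2i},\qquad Y_{n+1}=\frac1{2i}\Bigl(Y_n'+q\sum_{a+b=n}Y_aY_b\Bigr),\qquad Z_n=-\overline{Y_n}.
\end{equation}
They yield formal series for $\sA,\sB,\sC$, with real coefficients $\sA_n$ and $\sC_n=\overline{\sB_n}$. The Hamiltonians are $I_n=\int qY_n\,dx$. By~\eqref{var} they are purely imaginary and $\delta I_n/\delta\bar q=-\sB_n/2$. Moreover, $2iI_{2m}$ is the sum of $\norm{D^mq}_{L^2}^2$ and of integrals of monomials with $2l+2$ factors and $2m-l$ derivatives, $l\ge1$.

\begin{definition}
Let $X_n=-i\partial_x\sB_{n-1}=2i\partial_x\,\delta I_{n-1}/\delta\bar q$. The equation attached to a real polynomial $\Omega(k)=\sum_{n=1}^N\omega_nk^n$ is
\begin{equation}\label{flow}
\partial_tu=X_\Omega(u):=\sum_{n=1}^N\omega_nX_n(u).
\end{equation}
The \emph{$j$th dNLS hierarchy equation}~\eqref{jth} is the case $\Omega=2^{2j-1}k^{2j}$.
\end{definition}

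All polynomials called $\Omega$ are real and vanish at $0$. We have $X_1(u)=u_x$, the case $j=1$ is~\eqref{dnls}, and $j=2$ gives
\begin{multline}\label{fourth}
u_t=-iu_{xxxx}+\partial_x\bigl(u^2\bar u_{xx}+4|u|^2u_{xx}+2u|u_x|^2\\
+3u_x^2\bar u+\tfrac{15i}2|u|^4u_x-\tfrac52|u|^6u\bigr).
\end{multline}
These are the equations of~\cite{Adams} with the reduction $r=-\bar q$ in place of $r=\bar q$. The reflection $x\mapsto-x$ converts one convention into the other.

\subsection{Transfer matrices}
Let $P_\Omega=\sum\omega_nP_n$, where
\[
P_N=-i\sum_{n=0}^{N-1}k^{N-n}\begin{pmatrix}\sA_n&\lambda^{-1}\sB_n\\\lambda^{-1}\sC_n&-\sA_n\end{pmatrix}.
\]
By~\eqref{abc} the sum in $\partial_xP_\Omega-[U,P_\Omega]$ telescopes, and~\eqref{flow} says that this expression equals $U_t$. Given a smooth solution, define its \emph{transfer matrix} $T(x,t,\lambda)$ by $T_t=P_\Omega T$, $T|_{t=0}=I$. It is periodic in $x$, entire of finite order in $\lambda$, has determinant one and obeys~\eqref{sym}. Marking the objects at time $t$ by a tilde, we have
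\begin{equation}\label{T}
\tilde\Psi(x)T(0)=T(x)\Psi(x),\qquad \tilde M=TMT^{-1},\qquad T|_{\lambda=0}=I .
\end{equation}
In particular $\Delta$ is conserved.

We say that \emph{$\tilde q$ is reached from $q$ by $\Omega$} if one passes from $q$ to $\tilde q$ along smooth solutions for polynomials $\Omega_1,\dots,\Omega_p$, during times $t_1,\dots,t_p\in\R$, with $\Omega=\sum t_i\Omega_i$. The product of their transfer matrices again has all the properties just listed.

Finally, let $\psi(x,t)=T\psi(x,0)$ be the Floquet solution with multiplier $\mu$, and let
\[
Y^{(b)}=k^b\Bigl(Y-\sum_{n<b}k^{-n}Y_n\Bigr).
\]
The identity $\sA+k^{-1}\sB Y=1$ gives $\sA_n=-\sum_{a+b=n-1}\sB_aY_b$ for $n\ge1$. Hence, for $\Omega=k^N$,
\begin{equation}\label{flux}
i\partial_t\log\psi_1=k^N+\sum_{a+b=N-1}\sB_aY^{(b)} .
\end{equation}
The formula for general $\Omega$ follows by linearity.

\section{Statement of results}\label{s:res}

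\subsection{Prior work}
On the line, Bahouri and Perelman~\cite{BP} proved that~\eqref{dnls} is globally well-posed in $H^{1/2}$ for data of any mass. Harrop-Griffiths, Killip and Vi\c{s}an~\cite{HKV} showed that orbits are equicontinuous in $L^2$, and with Ntekoume~\cite{HKNV} they obtained global well-posedness in $L^2(\R)$.

On the torus, Herr~\cite{Herr} proved local well-posedness of~\eqref{dnls} in $H^{1/2}$. Fourier--Lebesgue data were treated in~\cite{GH,DNY}. For mass below $4\pi$, global well-posedness holds in $H^{1/2}$ by~\cite{Mosincat} and in $H^{1/6}$ by~\cite{KNV}. Recently Bahouri and Perelman~\cite{BP2} removed the mass restriction in $H^1(\T)$.

For $j\ge2$, Adams~\cite{Adams} proved local well-posedness in $H^s(\R)$ for $s\ge j/2$, as well as in Fourier--Lebesgue and modulation spaces, and global well-posedness in $H^{\lceil j/2\rceil}(\R)$ for small mass. He also showed that the periodic flow of~\eqref{fourth} is not $C^3$ in any Sobolev space. We know of no earlier low-regularity or large-data global well-posedness result for the periodic equations with $j\ge2$.

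The closest results for other hierarchies concern KdV. Klaus, Koch and Liu~\cite{KKL} treat all its flows on the circle, at a regularity that increases with the order. Kappeler and Molnar~\cite{KM} found the sharp threshold for the periodic fifth-order equation and studied its renormalisation in Birkhoff coordinates. The Lax operator of KdV is self-adjoint, whereas~\eqref{lax} is not.

\subsection{Main results}
We call a flow on $C^\infty(\T)$ \emph{globally well-posed in $H^s(\T)$} if it extends to a continuous map $\R\times H^s(\T)\to H^s(\T)$.

\begin{theorem}\label{t:wp}
For every $\Omega$ and $u_0\in C^\infty(\T)$, equation~\eqref{flow} has a unique smooth solution, and this solution is global. If $j\ge2$ and $s\ge j-1$, then the $j$th dNLS hierarchy equation is globally well-posed in $H^s(\T)$. The solutions satisfy the equation in the sense of distributions, and bounded sets of data have orbits that are bounded in $H^s(\T)$ uniformly in time.
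\end{theorem}

The threshold is sharp, and we can describe exactly what happens just below it.

\begin{theorem}\label{t:ill}
Let $j\ge2$. Suppose that smooth data $u_{0,\nu}$ converge weakly to $u_0$ in $H^{j-1}(\T)$ and that $\norm{\partial_x^{j-1}(u_{0,\nu}-u_0)}_{L^2}^2\to d$. Then the corresponding solutions of the $j$th equation satisfy
\[
u_\nu(x,t)\longrightarrow u(x-2jd\,t,t)\quad\text{in }L^2(\T),\text{ locally uniformly in }t .
\]
Consequently, if $s<j-1$ and $u_0$ is smooth and non-constant, then for all small $t\neq0$ the solution map at time $t$ is discontinuous at $u_0$, even from $H^s(\T)$ to $\mathcal D'(\T)$.
\end{theorem}

Our principal result is that counterterms from within the hierarchy restore well-posedness down to the critical space. It covers the flows of odd order as well. Up to a constant factor in time, the $j$th equation is the case $N=2j$.

\begin{theorem}\label{t:ren}
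For every $N\ge2$ there are real functionals $c_1,\dots,c_{N-1}$ on $C^\infty(\T)$, conserved by all flows~\eqref{flow}, such that
\begin{equation}\label{ren}
\partial_tu=X_N(u)+\sum_{n=1}^{N-1}c_n(u_0)X_n(u),\qquad u(t=0)=u_0,
\end{equation}
is globally well-posed in $H^s(\T)$ for every $s\ge0$. Each orbit is precompact in $H^s(\T)$, and the flows for different $N$ commute.
\end{theorem}

The counterterms are defined by the following rule. We will see that for smooth $u_0$ the Lyapunov exponent
\[
L_\Omega(k)=\lim_{t\to\infty}t^{-1}\log\norm{T(0,t,\lambda)}
\]
of the flow~\eqref{flow} exists off a discrete set of $k$, and that $\int_{\D_1}L_\Omega^2$ is a positive definite quadratic form in $\Omega$. Then $k^N+\sum c_n(u_0)k^n$ is the monic polynomial of degree $N$ minimising this form. So, like Wick ordering, the renormalisation is a Gram--Schmidt orthogonalisation.

\subsection{Discussion}
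The drift in Theorem~\ref{t:ill} is visible in~\eqref{fourth}. Adding a fast oscillation to $u$ changes the first three cubic terms, on average, by $-2du$, $-4du$ and $2du$. Molinet~\cite{Molinet} found a similar effect, a phase rotation, for the periodic cubic NLS.

Rough solutions are unique here as limits of smooth ones; we do not prove unconditional uniqueness. Nor do we claim that the $c_n$ are polynomials in the $I_n$. For $N=2j$ they extend continuously to $H^{j-1}(\T)$, see Remark~\ref{r:coeff}.

Several ideas are taken from elsewhere. The use of a scale at which the potential is small comes from~\cite{KNV,HKV}. That argument by itself determines the mass of the high frequencies only modulo $4\pi$, and we remove the ambiguity with a rotation number in the sense of~\cite{JM}. Smooth solutions are built from approximating flows of the type introduced in~\cite{KV}. For finite-gap potentials our harmonic functions are the imaginary parts of the classical quasi-energies, see~\cite{Krichever}. The description of flows by entire transfer matrices appears for the Toda lattice in~\cite{OR}. Our Liouville theorem is proved by an iteration over scales in the manner of~\cite{AL}.

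\section{Known estimates}\label{s:known}

\subsection{Multilinear estimates}
Let $m\ge1$ be an integer. We use the Sobolev product rule
\begin{equation}\label{prod}
H^{m-a}\cdot H^{m-b}\subset H^{m-a-b},\qquad a,b\ge0,\quad a+b\le2m,
\end{equation}
and Moser's inequality
\begin{equation}\label{moser}
\norm{\partial^m(fg)}_{L^2}\lesssim\norm{\partial^mf}_{L^2}\norm g_{L^\infty}+\norm f_{L^\infty}\norm{\partial^mg}_{L^2}.
\end{equation}
The next lemma is the argument behind the global result of~\cite{Adams}, with compactness in place of small mass as in~\cite{KNV}.

\begin{lemma}\label{l:gn}
Let $l\ge1$ and $|\alpha|=2m-l$. The form $\int\prod_{i=1}^{2l+2}\partial^{\alpha_i}f_i\,dx$ is weakly sequentially continuous on $H^m$. If the $f_i$ lie in a fixed compact subset of $L^2$, then for each $\eps>0$ it is bounded by $\eps\max_i\norm{\partial^mf_i}_{L^2}^2+C_\eps$.
\end{lemma}

\begin{proof}
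Integrating by parts, we may assume $\alpha_1\le m$ and $\alpha_i<m$ for $i>1$. Rellich's theorem gives the first claim. For the second, split each $f_i$ into a trigonometric polynomial of bounded degree and a remainder of $L^2$ norm at most $\eta$. Apply H\"older's inequality and the Gagliardo--Nirenberg inequality
\[
\norm{\partial^af}_{L^p}\lesssim\norm f_{H^m}^\theta\norm f_{L^2}^{1-\theta},\qquad m\theta=a+\tfrac12-\tfrac1p .
\]
The product of all remainders contributes $O(\eta^{2l}\max\norm{f_i}_{H^m}^2)$. In every other term we put the polynomials in $L^\infty$, and the total power of $H^m$ norms is less than two. Young's inequality completes the proof.
\end{proof}

\subsection{Subharmonic functions}
We refer to~\cite{Ransford} for the maximum principle and the Phragm\'en--Lindel\"of principle. For subharmonic functions that are locally bounded above, discrete sets are removable and may be ignored in both principles. We do so without comment.

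Harmonic measure in a slit disc gives, for subharmonic $v$ and $k\in\D_r$,
\begin{equation}\label{slit}
v(k)\le\sup_{(0,r)}v^++C\sqrt{|k|/r}\,\sup_{\D_r}v^+ .
\end{equation}
If $b\ge0$ is superharmonic in $\D_{2r}^+$, then
\begin{equation}\label{mean}
r^{-2}\int_{\D_r^+}b\le C\,b(ir).
\end{equation}
Indeed, let $G$ be the Green function of $\D_{2r}^+$. For $z\in\overline{\D_r^+}$, the mean of $G(\cdot,z)$ over $\D_r^+$ is at most $C\Im z/r\le C'G(ir,z)$. The maximum principle extends the bound $C'G(ir,z)$ to all $z$, and $b$ is an increasing limit of Green potentials.

\section{Estimates leading to well-posedness}\label{s:est}

\subsection{Floquet solutions}
For $\kappa\ge1$ we measure the size of $q$ at scale $\kappa$ by
\[
\eta_\kappa(q)=\kappa^{1/2}\sup_{|J|\le1/\kappa}\Bigl|\int_Jq\,dx\Bigr|,
\]
where $J$ runs over intervals. By Cauchy--Schwarz, $\eta_\kappa\to0$ uniformly on compact subsets of $L^2$. In terms of Littlewood--Paley pieces we also have $\eta_\kappa(q)\lesssim\sum_L\min(L/\kappa,\kappa/L)^{1/2}\norm{q_L}_{L^2}$, so
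\begin{equation}\label{pigeon}
\sum_{\kappa\in2^\N}\eta_\kappa(q)^2\lesssim\norm q_{L^2}^2 .
\end{equation}

\begin{lemma}\label{l:floq}
Let $q$ range over a bounded subset of $L^2$. There is $c>0$ such that, if $|k|=\kappa\ge1$, $0<\arg k<\pi$ and $\eta_\kappa(q)\le c\arg k$, then $k\notin\Sigma$ and $|Y|,|Z|<\kappa^{1/2}$. If moreover $k=i\kappa$, then $|Y|,|Z|\lesssim\kappa^{1/2}\eta_\kappa(q)$ and
\begin{equation}\label{lam}
-2\Im\Lambda(i\kappa)=\sum_\xi\frac{\kappa^2}{\kappa^2+\xi^2}|\hat q(\xi)|^2+O(\eta_\kappa(q)^2).
\end{equation}
\end{lemma}

\begin{proof}
Take $\lambda$ in the first quadrant. For any non-zero solution of~\eqref{lax}, the function $\vartheta=|\psi_1|^2-|\psi_2|^2$ satisfies
\[
\vartheta'=4\Re\lambda\,\bigl(\Im\lambda\,|\psi|^2+\Re(q\psi_2\bar\psi_1)\bigr).
\]
Divide $[x,x+1]$ into $\lceil\kappa\rceil$ equal intervals $J$. Since $\int_J\norm U\lesssim1$, the supremum and the total variation of $\psi_2\bar\psi_1$ on $J$ are $O(\inf_J|\psi|^2)$. Integration by parts gives
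\[
\Bigl|\int_Jq\psi_2\bar\psi_1\Bigr|\lesssim\eta_\kappa(q)\,\kappa^{1/2}\int_J|\psi|^2 .
\]
As $\Im\lambda=\kappa^{1/2}\sin(\frac12\arg k)$, we obtain $\vartheta(x+1)>\vartheta(x)$ for all $x$ if $c$ is small. For a Floquet solution with multiplier $z$ this reads $(|z|^2-1)\vartheta(x)>0$, which proves the first assertion.

For $k=i\kappa$, the operator $\cR$ is convolution with the probability density $2\kappa e^{-2\kappa y}1_{y>0}$. By~\eqref{ric}, the function $Y^2/k$ has supremum and variation $O(1)$ on intervals of length $1/\kappa$. The same integration by parts, applied in~\eqref{fix}, gives $|Y|\lesssim\kappa^{1/2}\eta_\kappa$, and $Z$ is treated likewise. Hence $Y=\frac1{2i}\cR\bar q+O(\eta_\kappa^2)$ in $L^2$, which implies~\eqref{lam}.
\end{proof}

\begin{lemma}\label{l:compact}
The following hold uniformly for $q$ in a compact set $\cK\subset L^2$.
\begin{enumerate}
\item For each $\delta>0$, the non-real points of $\Sigma$ with $|\arg k|\ge\delta$ form a bounded set, and $\gamma=\Im k+O(1)$ in $S_\delta$.
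\item For each $\eps>0$ we have $\gamma\le\log\norm{M(x)}\le|\Im k|+\eps|k|^{1/2}+C_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma~\ref{l:floq} applies for large $|k|$. In $S_\delta$ the operator $\cR$ is uniformly bounded on $L^2$, so~\eqref{fix} and $|Y|^2<|k|$ give $\norm Y_{L^2}\lesssim1$.

(2) Write $q=q_1+q_2$ with $\norm{q_2}_{L^1}\le\eps$ and $\norm{q_1}_{C^1}\le C_\eps$. For large $|\lambda|$, the change of unknown given by the matrix $I+\frac1{2i\lambda}\left(\begin{smallmatrix}0&q_1\\\bar q_1&0\end{smallmatrix}\right)$ turns $U$ into
\[
-ik\sigma_3+\lambda\begin{pmatrix}0&q_2\\-\bar q_2&0\end{pmatrix}+O_\eps(1+|q|).
\]
Now apply Gronwall's inequality. For bounded $\lambda$, apply it directly to~\eqref{lax}.
\end{proof}

\begin{lemma}\label{l:exp}
Let $m\ge1$, $\delta>0$, and let $q$ range over a bounded subset of $H^m$. For $0\le n\le2m+1$ and large $k\in S_\delta$, the differences
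\[
Y_n-\tfrac1{2i}\overline{D^nq},\qquad \sB_n-iD^nq,\qquad Y^{(n)}-\tfrac1{2i}\cR\overline{D^nq}
\]
are bounded in $H^{m-n+1}$. The discriminant of $q\in H^m$ determines $I_1,\dots,I_{2m}$, and it determines $I_0$ modulo $2\pi i$.
\end{lemma}

\begin{proof}
The first bound follows from~\eqref{rec} and~\eqref{prod} by induction. The second follows because $\sB_n+2Z_n$ is a sum of products of $Y_a$ and $Z_b$ with total index at most $n-1$.

The operators $\cR:H^a\to H^a$ and $k^{-1}\cR:H^a\to H^{a+1}$ are uniformly bounded in $S_\delta$. For large $k$, contraction yields a solution of the first equation in~\eqref{fix} that is bounded in $H^m$. Its multiplier has modulus $e^{\Im k+O(1)}>1$, so this solution is $Y$. This proves the third bound for $n=0$. The remaining cases follow by induction from~\eqref{prod} and
\begin{equation}\label{remrec}
Y^{(n+1)}=\frac1{2i}\cR\Bigl(Y_n'+q\sum_{a<n}Y_aY^{(n-a)}+qYY^{(n)}\Bigr),
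\end{equation}
which is obtained by subtracting~\eqref{rec} from~\eqref{ric}.

Finally, $Y^{(2m)}-Y_{2m}=k^{-1}Y^{(2m+1)}$ is bounded in $H^{-m}$ and tends to zero in $H^{-m-1}$. Hence $\Lambda=-ik+\sum_{n\le2m}k^{-n}I_n+o(|k|^{-2m})$, while $e^\Lambda$ depends only on $\Delta$.
\end{proof}

The same proof applies to $Z$. Thus the formal series for $Y,Z,\sB,\sC$ are asymptotic expansions in $S_\delta$, in every Sobolev norm, uniformly on bounded subsets of $C^\infty$.

\subsection{A-priori bounds and smooth solutions}
For $Q\subset C^\infty(\T)$, let $Q^*$ consist of those $q$ which can be joined to an element of $Q$ by an $L^2$-continuous path of smooth functions with constant $\Delta$. By Lemma~\ref{l:exp} all $I_n$, and in particular the mass $2iI_0$, are constant along such a path.

\begin{proposition}\label{p:apriori}
Let $s\ge0$. If $Q$ is bounded in $H^s$, then so is $Q^*$. If $Q$ is precompact in $H^s$, then so is $Q^*$.
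\end{proposition}

\begin{proof}
Boundedness in $L^2$ is conservation of mass. In all other cases $Q$ is precompact in $L^2$.

\emph{Step 1: the rotation number.} Let $k=-\kappa<0$. Then $(\bar\psi_2,\bar\psi_1)$ solves~\eqref{lax} whenever $\psi$ does. Hence $|\Psi_{11}|^2-|\Psi_{12}|^2=1$, and there is a Floquet solution with $|\psi_2(0)|\le|\psi_1(0)|$. For any such solution, $\psi_1(x)/(\Psi_{11}(x)\psi_1(0))$ has positive real part. If $\rho(q)$ denotes the increment of $\arg\psi_1$ over one period, it follows that
\[
|n\rho(q)-\arg\Psi_{11}(n)|\le\pi/2\qquad(n\in\N),
\]
where the argument is continued from $x=0$. So $\rho$ does not depend on the choice of $\psi$, and it is continuous on $L^2$ as a uniform limit of continuous functions. Since $e^{i\rho}$ is the phase of an eigenvalue of $M$, the function $\rho$ is constant along paths with constant $\Delta$.

\emph{Step 2: compactness in $L^2$.} Given a small $\eps>0$, choose $\kappa_0$ such that
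\[
\eta_\kappa(q_0)^2+\sum_\xi\frac{\xi^2}{\kappa^2+\xi^2}|\hat q_0(\xi)|^2\le\eps^2\qquad(q_0\in Q,\ \kappa\ge\kappa_0).
\]
Let $q\in Q^*$ be joined to $q_0\in Q$. By~\eqref{pigeon} there is $\kappa\in[\kappa_0,2^{C/\eps^2}\kappa_0]$ with $\eta_\kappa(q)\le\eps$. By Lemma~\ref{l:floq}, $\Lambda(\cdot\,;q)$ and $\Lambda(\cdot\,;q_0)$ are defined and continuous on the arc $|k|=\kappa$, $\pi/2\le\arg k<\pi$. They differ there by a constant in $2\pi i\Z$.

As $k\to-\kappa$ along the arc, $Y$ is bounded in $H^1$ by~\eqref{ric}. Each of its limit points is a periodic solution of~\eqref{ric} with $|Y|\le\kappa^{1/2}$. Therefore $\Im\Lambda\to\rho$ for both potentials, and the constant is zero by Step~1. Now~\eqref{lam} and equality of the masses give
\[
\sum_\xi\frac{\xi^2}{\kappa^2+\xi^2}|\hat q(\xi)|^2\lesssim\eps^2 .
\]
The upper bound for $\kappa$ does not depend on $q$, so $Q^*$ is precompact in $L^2$.

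\emph{Step 3: $s>0$.} Fix an integer $m>s$ and let
\[
[f]^2=\sum_\xi\min(1,|\xi|/\kappa)^{2m}|\hat f(\xi)|^2 .
\]
Write $f=f_{\rm lo}+f_{\rm hi}$, using a smooth Fourier cut-off that equals one on $[-\kappa,\kappa]$ and is supported in $[-2\kappa,2\kappa]$. From $fg=f_{\rm hi}g+f_{\rm lo}g_{\rm hi}+f_{\rm lo}g_{\rm lo}$ and~\eqref{moser} we get
\begin{equation}\label{kprod}
[fg]\lesssim[f]\,\norm g_{L^\infty}+\norm{f_{\rm lo}}_{L^\infty}[g].
\end{equation}
Define real numbers $b_l$ by
\[
\prod_{l=1}^m\frac{\xi^2}{\xi^2+l^2}=1-\sum_{l=1}^m\frac{b_l\,l^2}{\xi^2+l^2}.
\]
Then $\sum b_l=1$ and $\sum b_ll^{-2n}=0$ for $0<n<m$. By Step~2, for large $\kappa$ the functional
\[
\mathcal E_\kappa(q)=\norm q_{L^2}^2+2\sum_{l=1}^mb_l\Im\Lambda(il\kappa;q)
\]
is defined on $Q^*$ and constant along our paths. Its quadratic part has symbol $\prod_l\xi^2/(\xi^2+l^2\kappa^2)$ and is thus comparable to $[q]^2$. Let $\mathcal N$ be the remaining part. We claim that, for every $\eps>0$ and all large $\kappa$,
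\begin{equation}\label{nonlin}
|\mathcal N(q)|\le\eps[q]^2+C_\eps\kappa^{-2m}\qquad(q\in Q^*).
\end{equation}

The potentials $q_{\rm lo}+\tau q_{\rm hi}$, $0\le\tau\le1$, stay in a compact subset of $L^2$. For all of them, at $k=il\kappa$, we therefore have $\norm Y_{L^\infty}+\norm Z_{L^\infty}+\norm{q_{\rm lo}}_{L^\infty}=o(\kappa^{1/2})$ uniformly. Apply~\eqref{kprod} to~\eqref{fix}, to its analogue for $Z$, and to $\sB=-2Z+\sB YZ/k$ and $\sC=2Y+\sC YZ/k$. It follows that $Y,Z,\sB,\sC$ differ from their linear parts by functions of seminorm $o(1)[q]$. Since $|\int fq_{\rm hi}|\le[f][q]$, formula~\eqref{var} gives
\[
|\mathcal N(q)-\mathcal N(q_{\rm lo})|\le o(1)[q]^2 .
\]

It remains to treat $v=q_{\rm lo}$. Because the $I_n$ are imaginary, the choice of the $b_l$ gives
\[
\mathcal E_\kappa(v)=2\Im\sum_lb_l(il\kappa)^{-2m}\int vY^{(2m)}\,dx .
\]
Here $\cR$ is an average of translations. By~\eqref{remrec}, the non-quadratic part of each integral is therefore a finite combination of averages of the forms in Lemma~\ref{l:gn}, evaluated on translates of $v$, $\bar v$ and $Y$. By~\eqref{fix} these functions stay in a compact subset of $L^2$, and by~\eqref{moser} we have $\norm{\partial^mY}_{L^2}\lesssim\norm{\partial^mv}_{L^2}\lesssim\kappa^m[q]$. Lemma~\ref{l:gn} now proves~\eqref{nonlin}.

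Thus $[q]^2\lesssim[q_0]^2+\kappa^{-2m}$ for large $\kappa$, whenever $q$ is joined to $q_0\in Q$. Integrating against $\kappa^{2s-1}d\kappa$ over $[K,\infty)$, we find for large $K$ that
\[
\sum_{|\xi|\ge2K}|\xi|^{2s}|\hat q(\xi)|^2\lesssim\sum_\xi\min(1,|\xi|/K)^{2m-2s}|\xi|^{2s}|\hat q_0(\xi)|^2+K^{2s-2m}.
\]
Both assertions follow.
\end{proof}

\begin{proposition}\label{p:exist}
For every $\Omega$ and smooth $u_0$, equation~\eqref{flow} has a global smooth solution that is bounded in every $H^m$.
\end{proposition}

\begin{proof}
Let $\kappa$ be so large that $il\kappa\notin\Sigma(u_0)$ for $l\ge1$. Solve the Vandermonde system $\sum_{l=1}^Nd_l(il\kappa)^{-n}=\frac12\omega_{n+1}$, $0\le n<N$. Then $d_l=O(\kappa^{N-1})$. The vector field
\[
X^\kappa=-i\partial_x\sum_{l=1}^N\bigl(d_l\sB(il\kappa)+\overline{d_l\sC(il\kappa)}\bigr)
\]
is locally Lipschitz on the open subset of $H^m$, $m\ge1$, where these $N$ points avoid $\Sigma$. This is because $M_x=[U,M]$, so that $M$ has one more derivative than $q$.

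Its flow conserves $\Delta$. To see this, let $(\tilde\sA,\tilde\sB,\tilde\sC)$ be a periodic solution of~\eqref{abc} with parameter $z\ne k$. Using~\eqref{abc}, once directly and once after integrating by parts, we find that $\int(\sC\tilde\sB'+\sB\tilde\sC')$ equals both $2z$ and $2k$ times $\int(i\sB\tilde\sC-i\sC\tilde\sB-\tilde\sA\sA')$. So it vanishes. Since $(\bar\sA,\bar\sC,\bar\sB)$ solves~\eqref{abc} with the conjugate parameter, conservation follows from~\eqref{var}.

For fixed $\Delta$ we have $\norm{X^\kappa(q)}_{H^m}\le C(\norm q_{H^{m-1}})(1+\norm q_{H^m})$ by~\eqref{abc}. Starting from conservation of mass, induction on $m$ shows that the solution with datum $u_0$ is global and smooth. By Proposition~\ref{p:apriori} it is bounded in $C^\infty$, uniformly in $t$ and $\kappa$. On bounded subsets of $C^\infty$ the asymptotic expansions give $X^\kappa\to X_\Omega$ uniformly as $\kappa\to\infty$. The Arzel\`a--Ascoli theorem finishes the proof.
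\end{proof}

\subsection{Harmonic functions on the spectral curve}
In the rest of this section potentials belong to a compact set $\cK\subset L^2$, on which constants may depend. The set $E$ fills the positive half-line up to a discrete set. On the negative half-line it is thick in the following sense.

\begin{lemma}\label{l:thick}
There is $R_0$ such that for every subharmonic $v$ on $\C$ and every $r\ge R_0$ with $\Delta(-r)^2\neq4$,
\[
v(-r)\le\sup_{E\cap\D_{2r}}v^++15\,\frac{\gamma(-r)}r\,\sup_{\D_{2r}}v^+ .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:compact}, the spectrum is real in the disc $|k+r|\le r/2$. Off $\Sigma$ the function
\[
w=8r^{-2}\Re(k+r)^2+15\gamma/r
\]
is harmonic, and it is non-negative on $\R$. On the boundary circle, its first term is at least $1$ where $|\Im k|\le r/4$. On the rest of the circle the first term is at least $-2$ and $\gamma\ge r/5$. So $w\ge1$ on the whole circle, and the maximum principle gives the claim.
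\end{proof}

\begin{definition}
The \emph{spectral curve} of $q$ is
\[
\Gamma=\{(k,z):z+z^{-1}=\Delta(k),\ z\ne\pm1\}.
\]
We denote by $\cH_N(q)$ the space of real harmonic functions $h$ on $\Gamma$ with
\[
h(k,z^{-1})=-h(k,z),\qquad h(\bar k,\bar z)=h(k,z),\qquad \sup\,(1+|k|)^{-N}|h|<\infty .
\]
\end{definition}

For such $h$, the modulus $|h|$ is a subharmonic function of $k\in\C$ that vanishes on $E$. Off $\Sigma$ we write $h(k)=h(k,\mu(k))$. If this function vanishes on an open set, then $h=0$ by unique continuation.

Let $\norm h_r^2$ be the mean of $h(k)^2$ over $\D_r^+$. The functions $\Im k^n$ are orthogonal for this norm. We write $\pi_rh=\sum_{n=1}^Na_n(r)\Im k^n$ for the orthogonal projection onto the span of the first $N$ of them. The following is our Liouville theorem.

\begin{proposition}\label{p:liouville}
For all sufficiently large $R\in2^\N$, all $q\in\cK$ and $h\in\cH_N(q)$, and all dyadic $r\ge R$,
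\begin{equation}\label{growth}
r^{-N}\norm h_r\le CR^{-N}\norm{\pi_Rh}_R .
\end{equation}
In particular $\dim\cH_N(q)\le N$. Moreover, there is a number $\ell_N(h)$ with
\begin{equation}\label{lead}
|a_N(r)-\ell_N(h)|\le Cr^{-1/4}R^{-N}\norm{\pi_Rh}_R,
\end{equation}
and $r^{-N}\norm{h-\ell_N(h)\Im k^N}_r\to0$. The constant $C$ depends only on $\cK$ and $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation at one scale.} We show that for $r\ge1$ there is $g=\sum_{n\ge1}g_n\Im k^n$, with real $g_n$, such that
\begin{equation}\label{approx}
\norm{h-g}_r\lesssim r^{-1/4}\norm h_{8r}.
\end{equation}
Normalise $\sup_{\D_{4r}}|h|=1$. Then $\norm h_{8r}\gtrsim1$ by subharmonicity. Lemmas~\ref{l:thick} and~\ref{l:compact}(2) give $|h|\lesssim(1+|\xi|)^{-1/2}$ at points $\xi\in[-2r,2r]$. The function $\chi=\Re(1-ik)^{-1/2}$ is harmonic and comparable to $(1+|k|)^{-1/2}$ in the upper half-plane. The maximum principle in $\D_{2r}^+$ therefore yields
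\begin{equation}\label{bdry}
|h|\lesssim\Im k/r+\chi\quad\text{on }\overline{\D_r^+}.
\end{equation}
Let $g$ be the bounded harmonic function on $\D_r^+$ which equals $h$ on the semicircle and $0$ on the diameter. By reflection it has the required form, and it also satisfies~\eqref{bdry}.

To deal with the non-real spectrum we use the barrier
\[
b=\Im k-\gamma+C\sqrt r .
\]
By Lemma~\ref{l:compact} it is non-negative and superharmonic in $\D_{2r}^+$, and $b(ir)\lesssim\sqrt r$. On $\Sigma$ we have $b\ge\Im k$. Hence $|h-g|\lesssim b/r+\chi$ on the boundary of $\D_r^+\setminus\Sigma$, and so throughout this set. By~\eqref{mean} the mean of $|h-g|$ is $O(r^{-1/2})$. As $|h-g|\le2$, we obtain~\eqref{approx}.

\emph{Step 2: iteration.} With $r$ dyadic, let
\[
A=\sup_{r\ge R}r^{-N}\norm h_r<\infty,\qquad e(r)=r^{-N}\norm{h-\pi_rh}_r .
\]
Halving the radius multiplies the norm of $g-\pi_rg=\sum_{n>N}g_n\Im k^n$ by at most $2^{-N-1}$. So~\eqref{approx} implies $e(r/2)\le\frac12e(r)+Cr^{-1/4}A$ for $r\ge2R$. Since $e\le A$, iteration from infinity gives $e(r)\le Cr^{-1/4}A$ for $r\ge R$. Consequently
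\begin{equation}\label{coef}
|a_n(2r)-a_n(r)|\le Cr^{N-n-1/4}A .
\end{equation}
Summation yields $r^{n-N}|a_n(r)|\le R^{n-N}|a_n(R)|+CR^{-1/4}A$, and thus
\[
A\le CR^{-N}\norm{\pi_Rh}_R+CR^{-1/4}A .
\]
For large $R$ this is~\eqref{growth}. By~\eqref{coef}, $a_N(r)$ converges at the rate~\eqref{lead}, and $r^{n-N}a_n(r)\to0$ for $n<N$. Together with $e(r)\to0$, this proves the last statement.
\end{proof}

The flows supply elements of $\cH_N$. For a transfer matrix $T$ as in~\eqref{T}, at a fixed $x$, put
\[
f_T(k,z)=\log\norm{T(M-z^{-1})},\qquad(k,z)\in\Gamma .
\]
This function is subharmonic on $\Gamma$, and $f_T(\bar k,\bar z)=f_T(k,z)$ by~\eqref{sym}. Let $\psi,\varphi$ be eigenvectors of $M$ for $z,z^{-1}$, with $\det(\psi,\varphi)=1$. Then $e^{f_T}=|z-z^{-1}|\,|T\psi|\,|\varphi|$. The vectors $T\psi,T\varphi$ are normalised eigenvectors of $\tilde M$, so
\begin{equation}\label{sheets}
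f_T(k,z)+f_T(k,z^{-1})=\log\norm{M-z}+\log\norm{\tilde M-z}.
\end{equation}
Both norms on the right are at least $|z-z^{-1}|$.

\begin{lemma}\label{l:h}
For smooth $q$ the space $\cH_N(q)$ consists of functions $h_\Omega$, $\deg\Omega\le N$, which depend linearly on $\Omega$ and are characterised by
\[
h_\Omega(k)=\Im\Omega(k)+O(1)\quad\text{as }k\to\infty\text{ in each }S_\delta .
\]
In particular $h_\Omega$ depends on $q$ only through $\Delta$, and $\ell_N(h_\Omega)=\omega_N$.
\end{lemma}

\begin{proof}
Take a solution from Proposition~\ref{p:exist} with $\Omega=k^n$ and datum $q$. Then $|f_{T(t)}-f_I|\le Ct(1+|k|)^n$ for $t>0$. Along a sequence $t\to\infty$, the subharmonic functions $t^{-1}f_{T(t)}$ thus converge in $L^1_{\rm loc}(\Gamma)$ to a subharmonic function $h$. By~\eqref{sheets} it is odd under $z\mapsto z^{-1}$, and hence harmonic. So $h\in\cH_n(q)$. By~\eqref{flux} and Lemmas~\ref{l:floq} and~\ref{l:exp}, for large $k\in S_\delta$,
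\begin{equation}\label{sector}
f_{T(t)}(k,\mu)=\log\norm{M-\mu^{-1}}+t\Im\Omega(k)+O(1+|t|).
\end{equation}
Therefore $h=\Im k^n+O(1)$. The functions obtained for $n=1,\dots,N$ are linearly independent, and they span $\cH_N(q)$ by Proposition~\ref{p:liouville}.
\end{proof}

Let $q_\nu\to q$ in $L^2$. We say that $h_\nu\in\cH_N(q_\nu)$ \emph{converges} to $h\in\cH_N(q)$ if the $|h_\nu|$ are locally uniformly bounded and $h_\nu(k)\to h(k)$ for $k\notin\Sigma(q)$.

\begin{corollary}\label{c:basis}
Let smooth $q_\nu$ converge to $q$ in $L^2$. There are bases $e_1^\nu,\dots,e_N^\nu$ of $\cH_N(q_\nu)$ converging to a basis $e_1,\dots,e_N$ of $\cH_N(q)$, with $\ell_N(e_n^\nu)\to\ell_N(e_n)$ and $\ell_N(e_N)\ne0$. An element of $\cH_N(q)$ that is $o(|k|)$ in $S_{\pi/4}$ is zero.
\end{corollary}

\begin{proof}
Fix a large $R$. By~\eqref{growth} and Lemma~\ref{l:h} there is a unique $e_n^\nu$ with $\pi_Re_n^\nu=\Im k^n$, and $|e_n^\nu|\lesssim(1+|k|)^N$ uniformly in $\nu$. Away from the zeros of $\Delta^2-4$ the sheets of $\Gamma(q_\nu)$ converge locally to those of $\Gamma(q)$. By normal families, every subsequence has a further subsequence converging to some $e_n\in\cH_N(q)$ with $\pi_Re_n=\Im k^n$. By~\eqref{growth} this condition determines $e_n$, and the $e_n$ form a basis. The uniform rate~\eqref{lead} gives $\ell_N(e_n^\nu)\to\ell_N(e_n)$ and $|\ell_N(e_N)-1|\le CR^{-1/4}<1$.

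This holds for every $N$. Counting dimensions, we get $\ker\ell_1=0$ and $\ker\ell_N=\cH_{N-1}(q)$. So a non-zero $h$ lies in some $\cH_n(q)$, $n\ge1$, with $\ell_n(h)\ne0$. By the last statement of Proposition~\ref{p:liouville} it is not $o(|k|)$ in $S_{\pi/4}$.
\end{proof}

\subsection{The transfer matrix estimate}
The point of the next estimate is that its constants do not depend on $\Omega$, on time, or on any derivative of the solution.

\begin{proposition}\label{p:key}
There is $C$, and for each $0<\eps\le1$ there is $C_\eps$, with the following property. If $\tilde q\in\cK$ is reached from $q\in\cK$ by $\Omega$, with transfer matrix $T$, then for all $x$ and all $(k,z)\in\Gamma$,
\begin{equation}\label{key}
\log\norm{T(M-z^{-1})}\le h_\Omega(k,z)+|\Im k|+C\eps|k|^{1/2}+C_\eps .
\end{equation}
\end{proposition}

\begin{proof}
Let $F(k)$ be the larger of the two values of $f_T-h_\Omega$ over $k$. It is subharmonic on $\C$, symmetric under conjugation, and bounded above by a polynomial in $|k|$.

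We begin with a bound whose constants may depend on everything. The derivation of~\eqref{sector} applies to each smooth solution on a compact time interval. Together with~\eqref{sheets} and Lemma~\ref{l:compact}(2), it gives $F\le\Im k+O(|k|^{1/2})$ in each $S_\delta$. Applying the Phragm\'en--Lindel\"of principle in the two remaining sectors of opening $2\delta$, with $\delta$ arbitrarily small, we obtain
\begin{equation}\label{apr}
F\le|\Im k|+o(|k|).
\end{equation}

Now let $\phi(r)=\eps\sqrt r+K$. Here $K=K(\eps,\cK)$ is chosen so that $\log(2\norm M)\le|\Im k|+\phi(|k|)$ for all potentials in $\cK$; it will be enlarged below. Over $E$ we have $\bar z=z^{-1}$, so $h_\Omega=0$ and the two values of $f_T$ coincide. Hence~\eqref{sheets} gives $F(\xi)\le\phi(|\xi|)$ for $\xi\in E$. We also have $\gamma(\xi)\le\phi(|\xi|)$ on $\R$. By Lemma~\ref{l:thick} and~\eqref{apr},
\[
\beta:=\sup\{F^+(\xi)/\phi(|\xi|):\xi\in\R,\ \Delta(\xi)^2\neq4\}<\infty .
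\]
In the upper half-plane $\Re\sqrt{-2ik}\ge|k|^{1/2}$. So the Phragm\'en--Lindel\"of principle and~\eqref{apr} yield
\begin{equation}\label{pl}
F(k)\le|\Im k|+\sqrt2\,\beta\,\phi(|k|).
\end{equation}

It remains to bound $\beta$ in terms of $\cK$. Insert~\eqref{pl} into Lemma~\ref{l:thick}, and use $\gamma(-r)\le\min(\phi(r),C\sqrt r)$. For $r\ge R_1=R_1(\cK)$ this gives
\[
F(-r)\le(C+Cr^{-1/2}\beta)\phi(r)\le(C+\tfrac12\beta)\phi(r).
\]
For $0\le r\le R_1$ apply~\eqref{slit} in a much larger disc $\D_{R_2}$, where $R_2=R_2(\cK)$. If $K\ge R_2$, then $\phi(R_2)\le2K$ and
\[
F(-r)\le2K+C\sqrt{R_1/R_2}\,(1+\beta)K\le(C+\tfrac12\beta)\phi(r).
\]
On the positive half-line $F\le\phi$. Thus $\beta\le C+\frac12\beta$, and~\eqref{pl} becomes~\eqref{key}.
\end{proof}

Apply~\eqref{key} on both sheets along a global smooth solution and compare with~\eqref{sheets}. This shows that
\begin{equation}\label{lyap}
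f_{T(t)}=t\,h_\Omega+O(1)\quad\text{uniformly in $x$ and $t$, at each point of }\Gamma .
\end{equation}
Since
\begin{equation}\label{split}
(z-z^{-1})T=T(M-z^{-1})-T(M-z),
\end{equation}
the Lyapunov exponent of Section~\ref{s:res} is $L_\Omega=|h_\Omega|$.

\begin{proposition}\label{p:conv}
Let smooth $q_\nu$ converge to $q$ in $L^2$, and let $\tilde q_\nu$ be reached from $q_\nu$ by $\Omega_\nu$, where $\deg\Omega_\nu\le N$. If the functions $h_{\Omega_\nu}\in\cH_N(q_\nu)$ converge, then $\tilde q_\nu$ converges in $L^2$.
\end{proposition}

Note that the coefficients of $\Omega_\nu$ need not be bounded.

\begin{proof}
By Proposition~\ref{p:apriori}, all $q_\nu$ and $\tilde q_\nu$ lie in one compact set $\cK$. So it suffices to show that any two limit points $v_1,v_2$ of $\tilde q_\nu$ agree.

By~\eqref{key} and~\eqref{split}, the transfer matrices are bounded, for large $\nu$, on each circle $|k|=r$ avoiding the zeros of $\Delta^2-4$. They thus form a normal family in $\lambda$. Passing to subsequences, first for $x=0$ and then for all $x$ by~\eqref{T}, we obtain entire limits $T_1,T_2$. These satisfy~\eqref{T} with $\tilde q=v_1$ and $\tilde q=v_2$ respectively. Off $\Sigma$ both satisfy~\eqref{key} with the same function $h=\lim h_{\Omega_\nu}$.

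Fix $x$ and let $W=T_2T_1^{-1}$. The eigenprojections of $M$ sum to the identity, so
\[
(\Delta^2-4)W=\sum_{z=\mu,\mu^{-1}}T_2(M-z^{-1})\cdot(M-z^{-1})T_1^{-1}.
\]
The matrix $(M-z^{-1})T_1^{-1}$ is the adjugate of $-T_1(M-z)$ and has the same norm. When~\eqref{key} is applied to the two factors, $h(k,z)$ and $h(k,z^{-1})$ therefore cancel. On $\D_{2r}^+$ we obtain
\[
0\le\log\norm W\le b:=2\Im k-\log|\Delta^2-4|+C\eps\sqrt r+C_\eps .
\]
The function $b$ is superharmonic, and $b(ir)\le C\eps\sqrt r+C_\eps$ for large $r$ by Lemma~\ref{l:compact}(1). Now~\eqref{mean} and the subharmonicity of $\log\norm W$ give $\log\norm W=o(|k|^{1/2})$.

Since $W$ is unitary for $k>0$, letting $r\to\infty$ in~\eqref{slit} shows that $\norm W\equiv1$. So $W$ is constant in $\lambda$, and its value at $\lambda=0$ is $I$. Thus $T_1=T_2$ for all $x$. By~\eqref{T}, the potentials $v_1$ and $v_2$ have the same fundamental matrix, and hence $v_1=v_2$.
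\end{proof}

\section{Proofs of the well- and ill-posedness results}\label{s:proofs}

Applied to constant sequences $q_\nu$ and $\Omega_\nu$, Proposition~\ref{p:conv} shows that only one potential is reached from a smooth $q$ by $\Omega$. We call it $\Phi_\Omega q$. So smooth solutions of~\eqref{flow} are unique, they are given by $u(t)=\Phi_{t\Omega}u_0$, and $\Phi_{\Omega+\Omega'}=\Phi_\Omega\Phi_{\Omega'}$. With Proposition~\ref{p:exist}, this proves the first sentence of Theorem~\ref{t:wp}.

To prove global well-posedness in $H^s$ it suffices to show that $u_\nu(t_\nu)$ converges in $H^s$ whenever $t_\nu$ converges and the smooth data $u_\nu(0)$ converge in $H^s$. By Proposition~\ref{p:apriori}, all $u_\nu(t)$ then lie in a compact subset of $H^s$. Hence convergence in $L^2$ is enough. The same proposition gives the assertions on boundedness and precompactness of orbits.

\begin{proof}[Proof of Theorem~\ref{t:ren}]
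For $q\in L^2$ the form $\norm h_1^2$ is positive definite on $\cH_N(q)$, and $\ell_N\ne0$ by Corollary~\ref{c:basis}. Let $h^*(q)$ be the minimiser of this form under the constraint $\ell_N(h)=1$. For smooth $q$, Lemma~\ref{l:h} gives $h^*(q)=h_{\Omega^*(q)}$ with a monic polynomial
\[
\Omega^*(q)=k^N+\sum_{n=1}^{N-1}c_n(q)k^n
\]
that depends only on $\Delta$. As $L_\Omega=|h_\Omega|$, this is the rule stated in Section~\ref{s:res}. The solution of~\eqref{ren} is $\Phi_{t\Omega^*(u_0)}u_0$. Since $\Delta$ is conserved, these maps are flows, and they commute for different $N$.

Let smooth $q_\nu$ converge to $q$ in $L^2$, and let $t_\nu\to t$. In the bases of Corollary~\ref{c:basis}, the matrices of $\norm\cdot_1^2$ converge to a positive definite matrix, and the functionals $\ell_N$ converge to a non-zero functional. The coordinates of the minimisers therefore converge, so $t_\nu h^*(q_\nu)\to t\,h^*(q)$. By Proposition~\ref{p:conv}, $\Phi_{t_\nu\Omega^*(q_\nu)}q_\nu$ converges in $L^2$.
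\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:wp} and~\ref{t:ill}]
Put $m=j-1\ge1$ and $N=2m+2$. Let smooth $q_\nu$ converge weakly to $q$ in $H^m$, with
\[
\norm{D^m(q_\nu-q)}_{L^2}^2\to d'=4^{-m}d .
\]
We identify the limit of the functions $h_{k^N+jd'k}\in\cH_N(q_\nu)$.

For a smooth potential $v$ let
\[
J(k;v)=\sum_{a+b=N-1}\int\sB_aY^{(b)}\,dx .
\]
Integrate~\eqref{flux} in $x$ and $t$ and use~\eqref{lyap}. For large $k\in S_{\pi/4}$, it follows that $h_{k^N}(k;q_\nu)-\Im k^N$ is the time average of $\Im J(k;\Phi_{tk^N}q_\nu)$. These orbits are uniformly bounded in $H^m$.

If $a+b=2m+1$, then $H^{m-a}$ is dual to $H^{m-b+1}$, and $H^{m-a+1}$ is dual to $H^{m-b}$. By Lemma~\ref{l:exp} we may thus replace both factors in $J$ by their linear parts, with a bounded error:
\begin{equation}\label{J}
J(k;v)=jk\sum_\xi\frac{\xi}{k-\xi}\,\xi^{2m}|\hat v(\xi)|^2+O(1).
\end{equation}
This holds uniformly for large $k\in S_{\pi/4}$ and $v$ bounded in $H^m$.

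Let $\mathcal V$ be the set of potentials with the same discriminant as $q$ that lie in a closed ball of $H^m$ containing all the orbits. It is weakly compact, and $I_{2m}$ is constant on it by Lemma~\ref{l:exp}. By Lemma~\ref{l:gn} the functional $2iI_{2m}(v)-\norm{D^mv}_{L^2}^2$ is weakly sequentially continuous. This has two consequences. First, $\mathcal V$ is compact in $H^m$. Second, if points $v_\nu$ on the orbits of the $q_\nu$ converge weakly to $v$ along a subsequence, then $v\in\mathcal V$ and
\[
\lim\norm{D^mv_\nu}_{L^2}^2-\norm{D^mv}_{L^2}^2=2i\bigl(\lim I_{2m}(q_\nu)-I_{2m}(q)\bigr)=d' .
\]
Since $\xi/(k-\xi)\to-1$ as $|\xi|\to\infty$, the sum in~\eqref{J} for $v_\nu$ converges to the sum for $v$, minus $d'$. By compactness, the sum for $v$ tends to zero as $k\to\infty$, uniformly on $\mathcal V$. Moreover $h_k=\gamma=\Im k+O(1)$ uniformly in $\nu$. Altogether,
\begin{equation}\label{limit}
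\limsup_{\nu\to\infty}\bigl|h_{k^N+jd'k}(k;q_\nu)-\Im k^N\bigr|=o(|k|)\quad\text{in }S_{\pi/4}.
\end{equation}

The coordinates of these functions in the bases of Corollary~\ref{c:basis} are bounded. Otherwise, after normalising them, we would find a non-zero element of $\cH_N(q)$ vanishing on an open set. Every limit point equals $\Im k^N+o(|k|)$ in $S_{\pi/4}$, and by Corollary~\ref{c:basis} only one element of $\cH_N(q)$ does so. Thus $h_{k^N+jd'k}(\cdot\,;q_\nu)$ converges, and its limit depends only on $q$.

Let $u_\nu$ solve the $j$th equation with datum $q_\nu$, and let $t_\nu\to t$. We have $\Phi_{ak}v=v(\cdot+a)$ and $2^{2j-1}jd'=2jd$. So Proposition~\ref{p:conv}, with $\Omega_\nu=2^{2j-1}t_\nu(k^N+jd'k)$, shows that
\[
u_\nu(\cdot+2jd\,t_\nu,t_\nu)\quad\text{converges in }L^2 .
\]
Interlacing two sequences, possibly with different values of $d$, we see that the limit depends only on $q$ and $t$.

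The case $d=0$ proves well-posedness in $H^s$ for $s\ge j-1$. By~\eqref{prod} the polynomial map $\sB_{N-1}:H^m\to H^{-m-1}$ is continuous, so the limits solve the equation in the sense of distributions. This proves Theorem~\ref{t:wp}. The case of general $d$ is the convergence claimed in Theorem~\ref{t:ill}.

Finally, let $u_0$ be smooth and non-constant, and take
\[
u_{0,\nu}=u_0+(2\pi\nu)^{1-j}e^{2\pi i\nu x}.
\]
Then $d=1$ and $u_{0,\nu}\to u_0$ in $H^s$ for every $s<j-1$, while $u_\nu(x,t)\to u(x-2jt,t)$. Choose $\xi\ne0$ with $\hat u_0(\xi)\ne0$. For small $t\ne0$, the Fourier coefficients of $u(\cdot-2jt,t)$ and $u(\cdot,t)$ at $\xi$ differ. This proves the discontinuity.
\end{proof}

\begin{remark}\label{r:coeff}
For $n<N=2j$ the analogue of $J$ is $O(1)$ on bounded subsets of $H^{j-1}$, again by Lemma~\ref{l:exp}. So if $q_\nu\to q$ in $H^{j-1}$, the argument above shows that $h_k,\dots,h_{k^N}$ converge to a basis of $\cH_N(q)$. The counterterms $c_n(q_\nu)$ are the coordinates of $h^*(q_\nu)$ in these bases, so they converge too. Thus they extend continuously to $H^{j-1}(\T)$, the space in which no renormalisation is needed.
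\end{remark}

\end{document}
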